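# A hyperbolic group for a Frobenius *P*-category

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** Throughout, $p$ is a prime, $P$ is a finite $p$-group and $\mathcal F$ is a *Frobenius $P$-category* in the sense of Puig [24], that is, a saturated fusion system over $P$. For any group $\Gamma$ containing $P$, denote by $\mathcal F_\Gamma$ the category of subgroups of $P$ and of homomorphisms induced by conjugation in $\Gamma$. We call $P$ a *Sylow $p$-subgroup* of $\Gamma$ if every finite $p$-subgroup of $\Gamma$ is conjugate into $P$. The category $\mathcal F$ is *exotic* if it is not of the form $\mathcal F_G$ for a finite group $G$ with Sylow $p$-subgroup $P$.

**1.2.** Much of the $p$-local structure of a finite group survives without the group. Any $\mathcal F$ has a Hecke algebra inside the double Burnside ring of $P$ [25]. It has a unique *perfect locality*, or centric linking system, $\mathcal L$ [8], and hence a classifying space $B\mathcal F=|\mathcal L|^\wedge_p$. The mod $p$ cohomology of this space is the ring $H^*(\mathcal F)\subset H^*(P,\mathbb F_p)$ of stable elements [7]. However, when Puig compares his algebra with an ordinary Hecke algebra in [25, §8], he needs the transporter category of an actual group. This raises the question of whether there is always a group behind all these structures, necessarily an infinite one when $\mathcal F$ is exotic.

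**1.3.** Partial answers are known. Leary and Stancu [18] and Robinson [27] construct virtually free groups $\Gamma$ with Sylow $p$-subgroup $P$ and $\mathcal F_\Gamma=\mathcal F$. For suitable amalgams, $\mathcal L$ is a quotient of the transporter category ([4] for the Solomon categories, [20] in general), and $H^*(\mathcal F)$ is a retract of $H^*(\Gamma,\mathbb F_p)$ [20]. But these groups can have the wrong cohomology, already for the fusion of $GL_n(2)$ with $n\ge5$ [11]; agreement up to $F$-isomorphism is studied in [28]. Park [23] realizes $\mathcal F$ in a finite group in which $P$ need not be Sylow, again without realizing the cohomology. To our knowledge, it has remained open whether some group realizes both $\mathcal F$ and $H^*(\mathcal F)$.

**1.4.** Here we answer the question in full (Theorem 5.3).

**1.4.1** *Every Frobenius $P$-category $\mathcal F$ is of the form $\mathcal F_\Gamma$ for a word-hyperbolic group $\Gamma$, linear over $\mathbb Z$, which has $P$ as a Sylow $p$-subgroup and satisfies $B\Gamma^\wedge_p\simeq B\mathcal F$.*

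The same group yields $\mathcal L$, the classifying spaces of all the centralizers $C_{\mathcal F}(Q)$, and all the self-equivalences of $B\mathcal F$. Its finite quotients give a Cartan–Eilenberg theorem, with a finite group, for exotic categories (Theorem 6.2).

**1.4.2** *There is a finite group $G$ containing $P$ such that $\mathcal F_G=\mathcal F$ and the image of $H^*(G,\mathbb F_p)\to H^*(P,\mathbb F_p)$ is exactly $H^*(\mathcal F)$.*

Of course, $P$ is not Sylow in $G$ when $\mathcal F$ is exotic.

**1.5.** We prove a general theorem on finite categories (Theorem 4.1) and apply it to $\mathcal L$, whose existence and uniqueness we take as known. For a prime $\ell\neq p$, we subdivide the category twice, each time enlarging the automorphism groups by finite $\ell$-groups, which mod $p$ homology does not see. The first enlargement produces non-positive curvature and the second produces hyperbolicity.

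This strategy descends from Kan and Thurston [15] and Leary [16]. The use of finite groups for this purpose goes back to Leary and Nucinkis [17] and, in the hyperbolic setting, to Januszkiewicz and Świątkowski [14]. Those results prescribe the homotopy type of a space. Here we must also prescribe finite subgroups, their fusion and the homology of their centralizers.

## 2. The categorical framework

**2.1.** Fix a prime $\ell$. Homotopical terms applied to a category refer to its nerve. We call a category $\mathcal D$ *cancellative* if it is finite and all its morphisms are both monomorphisms and epimorphisms. Its endomorphisms are then invertible. Moreover, the categories of morphisms to an object $d$, of morphisms from $d$, and of factorizations of a morphism $\alpha$ are equivalent to posets, which we denote by $\mathcal D_{\le d}$, $\mathcal D_{\ge d}$ and $\mathcal D_\alpha$.

A simplicial complex is *flag* if any set of pairwise adjacent vertices spans a simplex. We call a poset *flag* if it is the poset of simplices, the empty one included, of a flag complex. We call it *square-free* if, in addition, every $4$-cycle of this complex has a diagonal. A product of flag posets is flag, since it corresponds to the join of the complexes.

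**2.2.** For a finite group $Q$, let $\mathcal D^Q$ be the category of pairs $(d,\rho)$, with $\rho\colon Q\to\operatorname{Aut}(d)$ a homomorphism, and of $Q$-equivariant morphisms. It is cancellative if $\mathcal D$ is. We call a functor $\mathcal D\to\mathcal D'$ an *$\ell'$-equivalence* if, for every $Q$ of order prime to $\ell$, the functor $\mathcal D^Q\to\mathcal D'^Q$ induces an isomorphism in homology with coefficients in $\mathbb Z[1/\ell]$.

**2.3.** Let $\mathcal C$ be cancellative. As in [29] and [19], consider the category $\operatorname{Ch}(\mathcal C)$ of chains $\sigma=(c_0\to\dots\to c_k)$ of non-invertible morphisms, with $k\ge0$. A morphism $\sigma\to\tau$ is an isomorphism from $\sigma$ onto a subchain of $\tau$. An isomorphism of chains is determined by any one of its components, and it follows that $\operatorname{Ch}(\mathcal C)$ is cancellative.

To enlarge $\sigma$, one chooses a possibly empty chain in each of the following posets: $\mathcal C_{<c_0}$, the proper factorizations of each $c_{j-1}\to c_j$, and $\mathcal C_{>c_k}$. Hence

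$$\operatorname{Ch}(\mathcal C)_{\ge\sigma}\ \text{ is flag.}\tag{2.3.1}$$

The functor $\operatorname{Ch}(\mathcal C)\to\mathcal C$ sending $\sigma$ to $c_k$ is a homotopy equivalence by Quillen's Theorem A [26]. Indeed, its comma category over $c$ is equivalent to the barycentric subdivision of $\mathcal C_{\le c}$, a poset with a greatest element. Since $\operatorname{Ch}(\mathcal C)^Q=\operatorname{Ch}(\mathcal C^Q)$, this functor is an $\ell'$-equivalence.

**2.4.** Let $\mathcal D$ be cancellative. The objects of its *twisted arrow category* $\operatorname{Tw}(\mathcal D)$ are the morphisms $\alpha\colon d\to d'$. A morphism from $\alpha$ to $\beta$ is a pair $(u,v)$ with $\beta=v\alpha u$. This category is cancellative, and by definition

$$\operatorname{Tw}(\mathcal D)_{\ge\alpha}\cong(\mathcal D_{\le d})^{\rm op}\times\mathcal D_{\ge d'},\qquad \operatorname{Tw}(\mathcal D)_{\le\alpha}\cong\{\text{closed intervals of }\mathcal D_\alpha\}.\tag{2.4.1}$$

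The functor $\operatorname{Tw}(\mathcal D)\to\mathcal D$ sending $\alpha$ to $d'$ is a homotopy equivalence [26, §1]. Since $\operatorname{Tw}(\mathcal D)^Q\cong\operatorname{Tw}(\mathcal D^Q)$, it is an $\ell'$-equivalence.

**2.5.** A *model* over a finite poset $\Pi$ consists of a finite $\ell$-group $K$ and a functor $M$ from $\Pi$ to nonempty transitive $K$-sets. We also write $M$ for the disjoint union of the sets $M(\pi)$, ordered by setting $m\le m'$ when $m'$ is the image of $m$ under one of the structural maps.

Given a cancellative category $\mathcal D$ and a functor $t\colon\mathcal D\to\Pi$, let $\mathcal D[M]$ be the category of pairs $(d,m)$ with $m\in M(t(d))$. A morphism $(d,m)\to(d',m')$ is a pair $(\alpha,k)$, where $\alpha\colon d\to d'$ and $k\in K$ satisfy $km\le m'$. Composition is componentwise. This category is cancellative, and $\operatorname{Aut}(d,m)=\operatorname{Aut}(d)\times K_m$, where $K_m$ is the stabilizer of $m$.

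**Lemma 2.6.** *The projection $\mathcal D[M]\to\mathcal D$ is an $\ell'$-equivalence. It induces isomorphisms $\mathcal D[M]_{\ge(d,m)}\cong\mathcal D_{\ge d}$, and hence isomorphisms between posets of factorizations. If $t$ induces an isomorphism $\mathcal D_{\le d}\cong\Pi_{\le t(d)}$, then $\mathcal D[M]_{\le(d,m)}\cong M_{\le m}$.*

**Proof:** The category $\mathcal D[M]$ is the Grothendieck construction of the functor sending $d$ to the action groupoid of $K$ on $M(t(d))$. This groupoid is equivalent to a finite $\ell$-group, so it is $\mathbb Z[1/\ell]$-acyclic. By Thomason's theorem [30], $|\mathcal D[M]|$ is the homotopy colimit of the nerves of these groupoids. Thus the projection is a $\mathbb Z[1/\ell]$-homology equivalence. If $\ell$ does not divide $|Q|$, every homomorphism $Q\to K$ is trivial, so $\mathcal D[M]^Q=\mathcal D^Q[M]$ and the same argument applies.

Up to isomorphism, a morphism from or to $(d,m)$ has the form $(\alpha,1)$. For a morphism from $(d,m)$, the target is determined by $\alpha$. A morphism to $(d,m)$ is given by $\alpha\colon d'\to d$ together with an element $m'\le m$ of $M(t(d'))$. This proves the remaining assertions. ∎

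**2.7.** Suppose that a group $\Gamma$ acts on a cube complex $Z$ so that the stabilizer of any cube fixes it pointwise. Let $[Z/\Gamma]$ be the category whose objects are the cubes, a morphism $e\to e'$ being an element $g\in\Gamma$ with $ge\subset e'$. The next result is the developability theorem of Gromov and Haefliger, in the form we need.

**Proposition 2.8.** *Let $\mathcal E$ be a connected cancellative category. Assume, for every object $e$, that $\mathcal E_{\ge e}$ is flag and that $\mathcal E_{\le e}$ is the poset of nonempty faces of a cube, on which $\operatorname{Aut}(e)$ acts trivially. Then $\mathcal E$ is equivalent to $[Z/\Gamma]$ for a group $\Gamma$ acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $Z$.*

**Proof:** Replace $\mathcal E$ by a skeleton, and choose a representative $\alpha\colon f\to e$ of each element of each $\mathcal E_{<e}$. The equality $g\alpha=\alpha\,\psi_\alpha(g)$ defines a homomorphism $\psi_\alpha\colon\operatorname{Aut}(e)\to\operatorname{Aut}(f)$, which is injective because $\alpha$ is an epimorphism. A composite of two representatives differs from a representative by a unique automorphism of its source.

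These data form a complex of finite groups over a finite cube complex, and $\mathcal E$ is, up to reversing the arrows, its associated category [6, III.$\mathcal C$.2]. The link of $e$ in the local development has $\mathcal E_{\ge e}$ as its poset of simplices. By Gromov's flag criterion [6, II.5.18], the complex of groups is non-positively curved. By [6, III.$\mathcal C$.4.17], it is therefore developable, and its simply connected development $Z$ is $\mathrm{CAT}(0)$. We take $\Gamma$ to be its fundamental group. ∎

## 3. Two models

**3.1.** Fix a finite nonempty set $I$, and let $\Pi_1$ be the poset of its nonempty subsets. A *flow* is a function $f\colon I\times I\to\mathbb F_\ell$ with $f(i,i)=0$ and $f(i,j)=-f(j,i)$. Set $\partial f(i)=\sum_jf(i,j)$. The values of $\partial f$ have sum zero. Conversely, a function with sum zero supported on $J\in\Pi_1$ is of the form $\partial g$ for a flow $g$ supported on $J\times J$.

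Choose $b\colon I\to\mathbb F_\ell$ with $\sum_ib(i)=1$. For $J\in\Pi_1$, let $M(J)$ be the set of flows $f$ with $\partial f=b$ outside $J$, modulo the flows supported on $J\times J$. Let $K$ be the group of flows with $\partial f=0$, acting by addition. By the preceding paragraph, $M(J)$ is a nonempty transitive $K$-set. With the obvious maps, this is a model over $\Pi_1$.

**Proposition 3.2.** *For every $m\in M$, the poset $(M_{\le m})^{\rm op}$ is flag.*

**Proof:** Let $m\in M(J)$ be the class of $f$. For $u\in J$, call a *row at $u$* any function $r\colon I\to\mathbb F_\ell$ such that
$$r(u)=0,\qquad r(j)=f(u,j)\ \text{ for } j\notin J,\qquad \sum_jr(j)=b(u).$$
Say that a row $r$ at $u$ and a row $r'$ at $v\ne u$ are *compatible* if $r(v)=-r'(u)$.

For a proper subset $U$ of $J$, an element of $M(J-U)$ below $m$ is the same thing as a family of pairwise compatible rows indexed by $U$. There is no such family indexed by $J$, since it would define a flow with boundary $b$ on the whole of $I$. Thus $(M_{\le m})^{\rm op}$ is the poset of all sets of pairwise compatible rows. ∎

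**3.3.** For the second model we need finite $\ell$-groups with a system of retractions. The use of retractions to control the links of a simplex of groups comes from [14] and [3]. Wreath products give a short construction which is sufficient here.

**Lemma 3.4.** *There is a finite $\ell$-group $\Lambda$, generated by elements $s_i$ of order $\ell$ for $i\in I$, such that the subgroups $\Lambda_J=\langle s_j\mid j\in J\rangle$ satisfy the following conditions.*

**3.4.1** *For each $J\subset I$, there is a homomorphism $\Lambda\to\Lambda_J$ fixing $s_j$ for $j\in J$ and killing the other generators.*

**3.4.2** *Let $i\ne j$ belong to $J\subset I$. If $a,a'\in\Lambda_{J-i}$ and $b,b'\in\Lambda_{J-j}$ satisfy $ab=b'a'$, then $a$ or $b$ belongs to $\Lambda_{J-\{i,j\}}$.*

**Proof:** Let $F_J$ be the free product of cyclic groups $\langle s_j\rangle$ of order $\ell$, for $j\in J$. By induction on $|J|$, we construct normal subgroups $N_J$ of $\ell$-power index in $F_J$ such that, for $J'\subset J$,

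$$N_{J'}\subset N_J\quad\text{and the retraction }F_J\to F_{J'}\text{ maps }N_J\text{ into }N_{J'}.\tag{3.4.3}$$

Then $\Lambda_{J'}=F_{J'}/N_{J'}$ embeds in $\Lambda_J=F_J/N_J$ as a retract, and $\Lambda=\Lambda_I$ satisfies 3.4.1. For $|J|\le1$ we take $N_J=1$.

Let $|J|\ge2$, let $i\neq j$ belong to $J$, and set $D=\Lambda_{J-\{i,j\}}$. Denoting by $A$ and $B$ the kernels of the retractions onto $D$, we have
$$\Lambda_{J-i}=A\rtimes D,\qquad\Lambda_{J-j}=B\rtimes D.$$
In the regular wreath product $A\wr B=A^B\rtimes B$, identify $A$ with the functions supported at $1$. The group $D$ acts on $A\wr B$, extending its actions on $A$ and on $B$. The finite $\ell$-group
$$W^J_{ij}=(A\wr B)\rtimes D$$
thus contains $\Lambda_{J-i}$ and $\Lambda_{J-j}$, and these inclusions define a homomorphism $\theta^J_{ij}\colon F_J\to W^J_{ij}$. Let $N_J$ be the intersection of the kernels of all the $\theta^J_{ij}$ and of all the maps $F_J\to F_{J'}\to\Lambda_{J'}$ with $J'\ne J$.

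The second half of 3.4.3 holds by definition. For the first half, let $J'\ne J$. By induction, the retraction onto $F_{J''}$, for $J''\ne J$, maps $N_{J'}$ into $N_{J'\cap J''}\subset N_{J''}$. If $J'$ omits $i$ or $j$, then $N_{J'}$ is contained in $N_{J-i}$ or in $N_{J-j}$, so $\theta^J_{ij}$ kills it. If $J'$ contains $i$ and $j$, the groups $A$, $B$, $D$ formed for $J'$ are subgroups of those formed for $J$. Then $W^{J'}_{ij}$ is a subgroup of $W^J_{ij}$ and $\theta^J_{ij}$ restricts to $\theta^{J'}_{ij}$, so again it kills $N_{J'}$. This proves 3.4.3.

Finally, suppose that $ab=b'a'$ as in 3.4.2. Moving the components in $D$ to the right, we obtain in $W^J_{ij}$ an equality
$$\alpha\beta d=\beta'\alpha'd',\qquad \alpha,\alpha'\in A,\quad\beta,\beta'\in B,\quad d,d'\in D.$$
Here $\alpha=1$ exactly when $a\in D$, and $\beta=1$ exactly when $b\in D$. The equality forces $d=d'$, $\beta=\beta'$ and $\alpha=\beta\alpha'\beta^{-1}$. In $A^B$, the left side of this last equality is supported at $1$ and the right side at $\beta$. Hence $\alpha=1$ or $\beta=1$. ∎

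**3.5.** Let $\Pi_2$ be the poset of nonempty faces of the cube $[0,1]^I$, which we identify with the poset of closed intervals in the lattice of subsets of $I$. By 3.4.1, we have $\Lambda_J\cap\Lambda_{J'}=\Lambda_{J\cap J'}$, and there are homomorphisms $\varepsilon_i\colon\Lambda\to\mathbb Z/\ell$ with $\varepsilon_i(s_j)=\delta_{ij}$. Let $K'$ be the intersection of their kernels.

A face $\pi$ has a set $J$ of free coordinates, and fixed coordinates $a_i\in\{0,1\}$ for $i\notin J$. Set
$$M'(\pi)=\{\,g\Lambda_J\mid\varepsilon_i(g)=a_i\ \text{ for all } i\notin J\,\}.$$
This is a nonempty transitive $K'$-set. With the maps given by inclusion of cosets, we obtain a model over $\Pi_2$.

**Proposition 3.6.** *For every $m\in M'$, the poset $(M'_{\le m})^{\rm op}$ is flag and square-free.*

**Proof:** Let $m=g\Lambda_J$. Consider the simplicial complex whose vertices are the cosets of the subgroups $\Lambda_{J-u}$, $u\in J$, contained in $m$, and whose simplices are the sets of cosets with nonempty intersection. Then $(M'_{\le m})^{\rm op}$ is the poset of simplices of the full subcomplex on the vertices $h\Lambda_{J-u}$ with $\varepsilon_u(h)\in\{0,1\}$. Both properties pass to full subcomplexes, so we prove them for the whole complex. After a translation, we may assume that $m=\Lambda_J$.

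Let $C_1,C_2,C_3$ be pairwise intersecting cosets of subgroups $\Lambda_{J_1},\Lambda_{J_2},\Lambda_{J_3}$. We may assume that $1\in C_1\cap C_2$. Choose $a\in C_1\cap C_3$ and $b\in C_2\cap C_3$, and let $r$ be the retraction onto $\Lambda_{J_1}$. From $a^{-1}b\in\Lambda_{J_3}$ we get $a^{-1}r(b)\in\Lambda_{J_3}$, so that $r(b)\in C_1\cap C_2\cap C_3$. Since $C_1\cap C_2$ is a coset of $\Lambda_{J_1\cap J_2}$, induction shows that any pairwise intersecting family of such cosets has a common element. The complex is therefore flag.

Now let $C_1,C_2,C_3,C_4$ be a $4$-cycle, formed by cosets of $\Lambda_{J-i},\Lambda_{J-j},\Lambda_{J-k},\Lambda_{J-l}$ respectively. Then $i\ne j$. After a translation we have
$$C_1=\Lambda_{J-i},\quad C_2=a\Lambda_{J-j},\quad C_3=ab\Lambda_{J-k},\quad C_4=\Lambda_{J-l},$$
with $a\in\Lambda_{J-i}$, $b\in\Lambda_{J-j}$ and $ab\in\Lambda_{J-l}\Lambda_{J-k}$.

Write $x_k$, $x_l$ and $x_{kl}$ for the images of $x$ under the retractions killing $s_k$, $s_l$, and both. If $x=uv$ with $u\in\Lambda_{J-l}$ and $v\in\Lambda_{J-k}$, then $x_l=uv_l$, $x_k=u_kv$ and $x_{kl}=u_kv_l$. Hence $x=x_l\,x_{kl}^{-1}\,x_k$. For $x=ab$, this reads
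$$(a_l^{-1}a)(b\,b_k^{-1})=(b_l\,b_{kl}^{-1})(a_{kl}^{-1}a_k).$$
By 3.4.2, either $a_l^{-1}a\in\Lambda_{J-j}$ or $b\,b_k^{-1}\in\Lambda_{J-i}$. In the first case $a_l\in C_2\cap C_4$. In the second, $ab\,b_k^{-1}\in C_1\cap C_3$. So the cycle has a diagonal. ∎

## 4. The hyperbolic group of a finite category

**Theorem 4.1.** *Let $\mathcal C$ be a connected cancellative category and $\ell$ a prime. There are a word-hyperbolic group $\Gamma$, acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $Z$, and a functor $\mathfrak f\colon[Z/\Gamma]\to\mathcal C$ with the following properties.*

**4.1.1** *The functor $\mathfrak f$ is an $\ell'$-equivalence. Moreover, for any finite group $Q$,*
$$\big|[Z/\Gamma]^Q\big|\simeq\coprod_\rho BC_\Gamma(\rho(Q)),$$
*where $\rho$ runs over the conjugacy classes of homomorphisms $Q\to\Gamma$.*

**4.1.2** *Every object $c$ of $\mathcal C$ is isomorphic to $\mathfrak f(e)$ for a cube $e$ such that $\Gamma_e\to\operatorname{Aut}(c)$ is split surjective.*

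**4.1.3** *There is a homomorphism from the group of isomorphism classes of self-equivalences of $\mathcal C$ to $\operatorname{Out}(\Gamma)$, for which the map $B\Gamma\to|\mathcal C|$ is equivariant up to homotopy.*

**Proof:** Define the *height* of an object of $\mathcal C$ as the greatest length of a chain of non-invertible morphisms ending at it. Let $I$ be the set of heights. Sending a chain to the set of heights of its terms defines a functor $t\colon\operatorname{Ch}(\mathcal C)\to\Pi_1$, and $t$ induces isomorphisms $\operatorname{Ch}(\mathcal C)_{\le\sigma}\cong(\Pi_1)_{\le t(\sigma)}$. Set
$$\mathcal D_1=\operatorname{Ch}(\mathcal C)[M].$$
By 2.3.1, Lemma 2.6 and Proposition 3.2, the posets $(\mathcal D_1)_{\ge d}$ and $((\mathcal D_1)_{\le d})^{\rm op}$ are flag for every object $d$. Moreover, for $\alpha\colon d\to d'$, the functor $t$ identifies $(\mathcal D_1)_\alpha$ with the interval $[t(d),t(d')]$.

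Sending $\alpha$ to this interval defines a functor $t'\colon\operatorname{Tw}(\mathcal D_1)\to\Pi_2$. By 2.4.1, the poset $\operatorname{Tw}(\mathcal D_1)_{\ge\alpha}$ is flag, and $t'$ induces an isomorphism $\operatorname{Tw}(\mathcal D_1)_{\le\alpha}\cong(\Pi_2)_{\le t'(\alpha)}$. Set
$$\mathcal D_2=\operatorname{Tw}(\mathcal D_1)[M'].$$
By Lemma 2.6 and Proposition 3.6, for every object $d$ the poset $(\mathcal D_2)_{\ge d}$ is flag, and $((\mathcal D_2)_{\le d})^{\rm op}$ is flag and square-free. For every morphism $\beta$, the functor $t'$ identifies $(\mathcal D_2)_\beta$ with a closed interval of $\Pi_2$, and such an interval is a Boolean lattice.

Finally, set $\mathcal E=\operatorname{Tw}(\mathcal D_2)$. By 2.4.1, $\mathcal E_{\ge\beta}$ is flag and $\mathcal E_{\le\beta}$ is the poset of faces of a cube. The automorphisms of $\beta$ act trivially on this cube, since they preserve $t'$. By §2, each functor in the sequence
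$$\mathcal E\to\mathcal D_2\to\operatorname{Tw}(\mathcal D_1)\to\mathcal D_1\to\operatorname{Ch}(\mathcal C)\to\mathcal C\tag{4.1.4}$$
is an $\ell'$-equivalence. In particular, $\mathcal E$ is connected. Proposition 2.8 now gives an equivalence $[Z/\Gamma]\simeq\mathcal E$, and we let $\mathfrak f$ be its composite with 4.1.4.

Each vertex $z$ of $Z$ corresponds to the identity of an object $d$ of $\mathcal D_2$. Let $h(z)\in\{0,\dots,|I|\}$ be the dimension of the face $t'(d)$. On any cube of $Z$, in suitable coordinates, $h$ is a constant plus the sum of the coordinates. By 2.4.1, the edges at $z$ along which $h$ decreases span the subcomplex of the link whose poset of simplices is $((\mathcal D_2)_{\le d})^{\rm op}$, and this is square-free. By Lemma 4.2 below, $Z$ is hyperbolic. Hence so is $\Gamma$.

The category $[Z/\Gamma]^Q$ is equivalent to the disjoint union of the categories $[Z^{\rho(Q)}/C_\Gamma(\rho(Q))]$. Each $Z^{\rho(Q)}$ is a nonempty convex subcomplex, hence contractible. This completes the proof of 4.1.1.

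For 4.1.2, start with the chain $(c)$, choose $m$ and $m'$ arbitrarily, and take the identity arrow at each of the two occurrences of $\operatorname{Tw}$. The resulting object of $\mathcal E$ has automorphism group $\operatorname{Aut}(c)\times K_m\times K'_{m'}$, which maps to $\operatorname{Aut}(c)$ by the projection.

A self-equivalence of $\mathcal C$ preserves heights, so it acts on all the terms of 4.1.4, compatibly with the functors and with composition. Isomorphic self-equivalences act by isomorphic functors. Since $|\mathcal E|\simeq B\Gamma$, this gives 4.1.3. ∎

**Lemma 4.2.** *Let $Z$ be a finite-dimensional $\mathrm{CAT}(0)$ cube complex. Let $h$ be a function from its vertices to $\{0,\dots,n\}$ which, on each cube, is a constant plus the sum of suitable coordinates. Assume that, at each vertex, the descending edges span a square-free subcomplex of the link. Then $Z$ is hyperbolic.*

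**Proof:** A *grid* is an isometric embedding $f$ of $\{0,\dots,a\}\times\{0,\dots,b\}$, with the $\ell^1$ metric, into the $1$-skeleton of $Z$. By [10, Theorem 3.1], $Z$ is hyperbolic if $\min(a,b)$ is bounded over all grids. Suppose that a grid exists with $a,b>2n$. For these $a$ and $b$, choose one for which $\sum h(f(x,y))$ is minimal.

Each unit square of the grid bounds a square of $Z$. Hence $h(f(x,y))=h_1(x)+h_2(y)$, where $h_1$ and $h_2$ change by $\pm1$ at each step. If $h_1$ had no interior local maximum, it would first decrease and then increase, forcing $a\le2n$. So it has one, at $x_0$ say. Likewise $h_2$ has one at $y_0$.

The four edges of the grid at $f(x_0,y_0)$ are descending and form a $4$-cycle in the link. This cycle has a diagonal. By symmetry, we may assume that the edges leading to $f(x_0\pm1,y_0)$ span a square.

Since the links are flag, this square and either adjacent vertical edge span a $3$-cube. Repeating the argument, we find for every $y$ a square spanned by the edges from $f(x_0,y)$ to $f(x_0\pm1,y)$. Replace each $f(x_0,y)$ by the opposite vertex of this square. This only interchanges two consecutive hyperplanes among the $a+b$ distinct hyperplanes crossed by the grid. Since distances count separating hyperplanes, the new map is again a grid. But $h$ has decreased by $2$ at each replaced vertex, contradicting minimality. ∎

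## 5. The case of a Frobenius *P*-category

**5.1.** A subgroup $R$ of $P$ is *$\mathcal F$-selfcentralizing* if each of its $\mathcal F$-conjugates contains its centralizer in $P$. These subgroups are the objects of the perfect locality $\mathcal L$ [7, Definition 1.7], which exists and is unique up to isomorphism [8]. It comes with a functor $\pi\colon\mathcal L\to\mathcal F$ and with a faithful functor $\delta$ from the transporter category of $P$ on the same objects. We use the following standard properties [22, §3].

**5.1.1** *The category $\mathcal L$ is cancellative. On morphisms from $R$ to $R'$, the functor $\pi$ is the orbit map for the free action of $Z(R)$. Moreover, $\alpha\,\delta(u)=\delta(\pi(\alpha)(u))\,\alpha$ for $\alpha\colon R\to R'$ and $u\in R$.*

**5.1.2** *If $R$ is fully normalized, then $\delta(N_P(R))$ is a Sylow $p$-subgroup of $\operatorname{Aut}_{\mathcal L}(R)$.*

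**5.1.3** *Every morphism is an isomorphism followed by an inclusion. An isomorphism $\alpha\colon R\to R'$ extends to a morphism $T\to T'$ whenever $R\trianglelefteq T$, $R'\trianglelefteq T'$ and $\alpha\,\delta(T)\,\alpha^{-1}\subset\delta(T')$.*

For a finite $p$-group $Q$, let $\mathcal L_Q$ be the full subcategory of $\mathcal L^Q$ on the objects $(R,\delta\eta)$ with $\eta\in\operatorname{Hom}(Q,R)$. Broto, Levi and Oliver prove that $|\mathcal L_Q|^\wedge_p\simeq\operatorname{Map}(BQ,B\mathcal F)$ [7, §4]. They also prove that, if $Q\subset P$ is fully centralized, the component of the inclusion in this mapping space is $BC_{\mathcal F}(Q)$ [7, Theorem 6.3].

**Lemma 5.2.** *The inclusion $\mathcal L_Q\subset\mathcal L^Q$ is a homotopy equivalence. Every component of $\mathcal L^Q$ contains an object $(P,\delta\eta)$. Two objects $(P,\delta\eta)$ and $(P,\delta\eta')$ lie in the same component if and only if $\eta'=\varphi\eta$ for an $\mathcal F$-morphism $\varphi\colon\eta(Q)\to P$.*

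**Proof:** By 5.1.2, every object of $\mathcal L^Q$ is isomorphic to some $(R,\delta\eta)$ with $\eta\colon Q\to N_P(R)$. Set $T=R\,\eta(Q)$. The inclusion of $R$ in $T$ is a morphism $\iota\colon(R,\delta\eta)\to(T,\delta\eta)$, whose target lies in $\mathcal L_Q$.

Let $\alpha\colon(R,\delta\eta)\to(R',\delta\eta')$ be any morphism to an object of $\mathcal L_Q$. Write it as an isomorphism $\alpha_0\colon R\to R''$ followed by an inclusion. Applying $\pi$ shows that $\eta'(Q)$ normalizes $R''$. Cancelling the inclusion then gives $\alpha_0\,\delta(\eta(u))\,\alpha_0^{-1}=\delta(\eta'(u))$ for all $u\in Q$. By 5.1.3, $\alpha_0$ extends to a morphism $T\to R''\eta'(Q)$, so $\alpha$ factors through $\iota$. Since $\iota$ is an epimorphism, the factorization is unique and $Q$-equivariant. Thus $\mathcal L_Q\subset\mathcal L^Q$ has a left adjoint, and it is a homotopy equivalence.

By 5.1.1, a morphism $(R,\delta\eta)\to(R',\delta\eta')$ of $\mathcal L_Q$ is a morphism $\alpha\colon R\to R'$ with $\pi(\alpha)\eta=\eta'$. In particular, $(R,\delta\eta)$ maps to $(P,\delta\eta)$, and the $\mathcal F$-conjugacy class of $\eta$ is constant on components. Conversely, by Alperin's fusion theorem [7, Theorem A.10], any $\mathcal F$-morphism is a composite of restrictions of automorphisms of selfcentralizing subgroups, and these lift to $\mathcal L$. ∎

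**Theorem 5.3.** *For any Frobenius $P$-category $\mathcal F$, there is a word-hyperbolic group $\Gamma$ containing $P$, acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, with the following properties.*

**5.3.1** *The group $P$ is a Sylow $p$-subgroup of $\Gamma$, and $\mathcal F_\Gamma=\mathcal F$.*

**5.3.2** *There is a homotopy equivalence $B\Gamma^\wedge_p\simeq B\mathcal F$ compatible with the maps from $BP$. In particular, restriction induces an isomorphism $H^*(\Gamma,\mathbb F_p)\cong H^*(\mathcal F)$. More generally, $BC_\Gamma(Q)^\wedge_p\simeq BC_{\mathcal F}(Q)$ for every fully centralized subgroup $Q$ of $P$.*

**5.3.3** *If $Q$ is $\mathcal F$-selfcentralizing, then $C_\Gamma(Q)=Z(Q)\times\Theta(Q)$, where $\Theta(Q)$ is $\mathbb F_p$-acyclic. The sets $\{g\in\Gamma\mid gQg^{-1}\subset R\}/\Theta(Q)$ are the sets of morphisms of a category isomorphic to $\mathcal L$.*

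**5.3.4** *The natural homomorphism from $\operatorname{Out}(\Gamma)$ to the group of homotopy classes of self-equivalences of $B\mathcal F$ is split surjective.*

**Proof:** Choose a prime $\ell\ne p$ and apply Theorem 4.1 to $\mathcal L$, which is connected because every object maps to $P$. By 4.1.2, there are a cube $e$ and an embedding of $P$ in $\Gamma_e$ lifting $\delta\colon P\to\operatorname{Aut}_{\mathcal L}(P)$. We identify $P$ with its image. For any finite $p$-group $Q$, the functor $\mathfrak f$ induces a mod $p$ homology equivalence
$$\coprod_\rho BC_\Gamma(\rho(Q))\simeq\big|[Z/\Gamma]^Q\big|\longrightarrow|\mathcal L^Q|\simeq|\mathcal L_Q|.\tag{5.3.5}$$
For $\eta\colon Q\to P$, it sends the object $(e,\eta)$ to $(P,\delta\eta)$.

In particular, 5.3.5 is a bijection on components. By Lemma 5.2, every homomorphism $Q\to\Gamma$ is therefore conjugate to one with image in $P$. Moreover, two homomorphisms $Q\to P$ are conjugate in $\Gamma$ exactly when they differ by an $\mathcal F$-morphism. This is 5.3.1.

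A mod $p$ homology equivalence becomes a homotopy equivalence after $p$-completion. Taking $Q=1$ gives $B\Gamma^\wedge_p\simeq B\mathcal F$, compatibly with the maps from $BP$ by the choice of the embedding. The assertion on cohomology follows from [7, Theorem 5.8]. Taking the component of the inclusion of a fully centralized subgroup $Q$, and using the results recalled in 5.1, completes the proof of 5.3.2.

Let $Q$ be selfcentralizing. The object $(Q,\delta)$ of $\mathcal L_Q$ has automorphism group $Z(Q)$. By 5.1.1, its morphisms to any object of its component form a free transitive $Z(Q)$-set. By Quillen's Theorem A, this component is equivalent to $BZ(Q)$.

On fundamental groups, 5.3.5 thus gives a homomorphism $C_\Gamma(Q)\to Z(Q)$ which induces an isomorphism in mod $p$ homology. It is the identity on $Z(Q)$. Indeed, $z\in Z(Q)\subset\Gamma_e$ is sent to the automorphism $\delta(z)$ of $(P,\delta|_Q)$, which corresponds to $z$ through the inclusion of $Q$ in $P$. If $\Theta(Q)$ denotes the kernel, then $C_\Gamma(Q)=Z(Q)\times\Theta(Q)$, and $\Theta(Q)$ is $\mathbb F_p$-acyclic by the Künneth formula.

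In particular, $\Theta(R)$ has no nontrivial homomorphism to a finite $p$-group, for any selfcentralizing $R$. Hence $gQg^{-1}\subset R$ implies $g^{-1}\Theta(R)g\subset\Theta(Q)$, and multiplication in $\Gamma$ defines a composition on the sets in 5.3.3. The group $Z(Q)$ acts freely on these sets, and the orbits are the $\mathcal F$-morphisms. The remaining axioms of [7, Definition 1.7] are identities between conjugations in $\Gamma$. We thus obtain a perfect locality for $\mathcal F$, which is isomorphic to $\mathcal L$ by uniqueness.

Finally, by [7, Theorem 8.1], the group of homotopy classes of self-equivalences of $B\mathcal F$ is identified with a group of isomorphism classes of self-equivalences of $\mathcal L$, namely the isotypical ones. Hence 4.1.3 provides the splitting in 5.3.4. ∎

**Remark 5.4.** The groups $\Theta(Q)$ cannot in general all be trivial. If they are, we get a functor from $\mathcal L$ to $\Gamma$ which is injective on $P$, so that $P$ embeds in $\pi_1|\mathcal L|$. But $|\mathcal L|$ is simply connected for the Solomon categories [9]. Note also that, for a finite group $\Gamma$, condition 5.3.4 expresses that $\Gamma$ realizes $\mathcal F$ *tamely* in the sense of [2]. Thus every Frobenius $P$-category is tamely realized by a hyperbolic group.

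## 6. The finite quotients

**6.1.** Keep the group $\Gamma$ and the complex $Z$ of Theorem 5.3. By Agol's theorem [1, Theorem 1.1], a hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex is virtually compact special. Such a group embeds in some $GL_n(\mathbb Z)$ [12], and so it is residually finite and virtually torsion-free. This completes the proof of 1.4.1.

Such a group is also *good* in the sense of Serre [21, §3]. Let $N$ run over the torsion-free normal subgroups of finite index in $\Gamma$. Goodness gives
$$\varinjlim_N H^*(\Gamma/N,\mathbb F_p)\cong H^*(\Gamma,\mathbb F_p),\qquad\varinjlim_N H^*(N,\mathbb F_p)=\mathbb F_p.\tag{6.1.1}$$
The use of goodness below to separate finite subgroups follows an idea found in [21] and [5].

**Theorem 6.2.** *We have $H^*(\mathcal F)\cong\varinjlim_NH^*(\Gamma/N,\mathbb F_p)$. For all sufficiently small $N$, the finite group $G=\Gamma/N$ contains $P$ and has the following properties.*

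**6.2.1** *The image of $H^*(G,\mathbb F_p)\to H^*(P,\mathbb F_p)$ is $H^*(\mathcal F)$.*

**6.2.2** *The group $G$ acts on a finite aspherical complex $Y$ such that $(EG\times_GY)^\wedge_p\simeq B\mathcal F$.*

**6.2.3** *We have $\mathcal F_G=\mathcal F$.*

**Proof:** The first assertion follows from 5.3.2 and 6.1.1. It implies 6.2.1, because $H^*(\mathcal F)$ is a finitely generated algebra [7, §5]. Since $N$ is torsion-free, $P$ embeds in $G$ and $N$ acts freely on $Z$. Thus $Y=Z/N$ is a finite aspherical complex with $EG\times_GY\simeq B\Gamma$, which gives 6.2.2.

Clearly $\mathcal F\subset\mathcal F_{\Gamma/N}$, and the finite category $\mathcal F_{\Gamma/N}$ decreases with $N$. It therefore suffices to prove that a homomorphism $\varphi\colon Q\to P$ lying in every $\mathcal F_{\Gamma/N}$ belongs to $\mathcal F$. By compactness, there is an element $g$ of the profinite completion $\hat\Gamma$ such that $\varphi(u)=gug^{-1}$ for all $u\in Q$.

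The group $\hat\Gamma$ acts on the compact space $\hat Z=\varprojlim_NZ/N$, whose Čech cohomology with coefficients in $\mathbb F_p$ is trivial by 6.1.1. By Smith's theorem [13, III.7], the fixed set of the finite $p$-group $Q$ on a compact $\mathbb F_p$-acyclic space is again $\mathbb F_p$-acyclic. In particular, $\hat Z^Q$ is connected.

Choose $z\in Z$ fixed by $P$, and fix some $N$. The images of $z$ and $g^{-1}z$ in $\hat Z$ are both fixed by $Q$, so their images in $Z/N$ are joined by a path in $(Z/N)^Q$. Lift this path to the covering space $Z$, starting at $z$. By uniqueness of lifts, the lifted path is fixed by $Q$. It ends at $\gamma^{-1}z$ for some $\gamma\in\Gamma$ having the same image as $g$ in $\Gamma/N$.

For $u\in Q$, the elements $\gamma u\gamma^{-1}$ and $\varphi(u)$ then both fix $z$ and are congruent modulo $N$. Since $N$ acts freely on $Z$, they are equal. Hence $\varphi$ belongs to $\mathcal F_\Gamma=\mathcal F$. ∎

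## References

[1] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[2] K. Andersen, B. Oliver and J. Ventura, *Reduced, tame and exotic fusion systems*, Proc. London Math. Soc. 105 (2012).

[3] G. Arzhantseva, M. Bridson, T. Januszkiewicz, I. Leary, A. Minasyan and J. Świątkowski, *Infinite groups with fixed point properties*, Geom. Topol. 13 (2009).

[4] M. Aschbacher and A. Chermak, *A group-theoretic approach to a family of 2-local finite groups constructed by Levi and Oliver*, Ann. of Math. 171 (2010).

[5] M. Boggi and P. Zalesskii, *Finite subgroups of the profinite completion of good groups*, Bull. London Math. Soc. (2025).

[6] M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Grundlehren 319, Springer, 1999.

[7] C. Broto, R. Levi and B. Oliver, *The homotopy theory of fusion systems*, J. Amer. Math. Soc. 16 (2003).

[8] A. Chermak, *Fusion systems and localities*, Acta Math. 211 (2013).

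[9] A. Chermak, B. Oliver and S. Shpectorov, *The linking systems of the Solomon 2-local finite groups are simply connected*, Proc. London Math. Soc. 97 (2008).

[10] A. Genevois, *Hyperbolicities in CAT(0) cube complexes*, Enseign. Math. 65 (2019).

[11] M. S. Gündoğan and E. Yalçın, *Cohomology of infinite groups realizing fusion systems*, J. Homotopy Relat. Struct. 14 (2019).

[12] F. Haglund and D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[13] G. Bredon, *Introduction to compact transformation groups*, Academic Press, 1972.

[14] T. Januszkiewicz and J. Świątkowski, *Simplicial nonpositive curvature*, Publ. Math. IHÉS 104 (2006).

[15] D. Kan and W. Thurston, *Every connected space has the homology of a $K(\pi,1)$*, Topology 15 (1976).

[16] I. Leary, *A metric Kan–Thurston theorem*, J. Topol. 6 (2013).

[17] I. Leary and B. Nucinkis, *Every CW-complex is a classifying space for proper bundles*, Topology 40 (2001).

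[18] I. Leary and R. Stancu, *Realising fusion systems*, Algebra Number Theory 1 (2007).

[19] A. Libman, *The normaliser decomposition for $p$-local finite groups*, Algebr. Geom. Topol. 6 (2006).

[20] A. Libman and N. Seeliger, *Homology decompositions and groups inducing fusion systems*, Homology Homotopy Appl. 14 (2012).

[21] A. Minasyan and P. Zalesskii, *Virtually compact special hyperbolic groups are conjugacy separable*, Comment. Math. Helv. 91 (2016).

[22] B. Oliver and J. Ventura, *Extensions of linking systems with $p$-group kernel*, Math. Ann. 338 (2007).

[23] S. Park, *Realizing a fusion system by a single finite group*, Arch. Math. 94 (2010).

[24] L. Puig, *Frobenius categories versus Brauer blocks*, Progress in Math. 274, Birkhäuser, 2009.

[25] L. Puig, *The Hecke algebra of a Frobenius $P$-category*, arXiv preprint, January 2011.

[26] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341, Springer, 1973.

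[27] G. Robinson, *Amalgams, blocks, weights, fusion systems and finite simple groups*, J. Algebra 314 (2007).

[28] N. Seeliger, *Assigning a classifying space to a fusion system up to F-isomorphism*, arXiv:1104.5331.

[29] J. Słomińska, *Homotopy colimits on E-I-categories*, Lecture Notes in Math. 1474, Springer, 1991.

[30] R. Thomason, *Homotopy colimits in the category of small categories*, Math. Proc. Cambridge Philos. Soc. 85 (1979).
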